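# Dynamics and Incomplete Scattering of Massless Particles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that asymptotic completeness fails for six massless particles in three dimensions, with kinetic energies $|p_j|$ and smooth short range pair potentials. One bound pair travels back and forth forever between two others. The cause is the singularity of $|p|$ at zero momentum, which allows us to prescribe locally the dispersion relation of a bound pair.

## Section 0. Introduction

Let $H$ be the Hamiltonian of $N$ particles in $\mathbb R^3$ with pair interactions. For a partition $\mathcal D$ of the particles into clusters, let $H_{\mathcal D}$ be $H$ without the potentials joining different clusters. We call a state $\psi$ *bound* if
$$\lim_{L\to\infty}\sup_t\|1(\max|x_i-x_j|>L)\,e^{-itH}\psi\|=0 .$$
We call it *clustering* if, for some $\mathcal D$ with at least two clusters and some vector $\psi_+$,
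$$\|e^{-itH}\psi-e^{-itH_{\mathcal D}}\psi_+\|\to0,\qquad t\to+\infty .$$
Asymptotic completeness implies that these two kinds of states span a dense subspace.

For non-relativistic particles with short range potentials, that is, $V_{ij}=O(|x|^{-\mu})$ with $\mu>1$, completeness was proved by Sigal and Soffer [Sig-Sof]; see also [Gr, De2]. For other kinetic energies, the Mourre estimate is known under suitable hypotheses [De1, Ge, Da], and scattering theory has been developed for charge transfer models [Zi]. The many-body problem with relativistic kinetic energy has remained open; see the discussions in [DyM, DyG].

Massless particles bring a further difficulty, the singularity of $|p|$ at $p=0$. Soffer [So] proved maximal and minimal velocity bounds for $|p|+V$ by treating each dyadic scale of low energies separately. Breeling and Soffer [BrSo] then studied the scattering of an electron, a photon and a fixed nucleus. These works lead to the question whether finite systems containing massless particles are complete. We show that in general they are not.

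Our model is
$$H=\sum_{j=1}^N|p_j|+\sum_{i<j}V_{ij}(x_i-x_j)\quad\text{on }L^2(\mathbb R^{3N}),\tag{0.1}$$
with real, smooth potentials satisfying
$$|\partial^\alpha V_{ij}(x)|\le C_\alpha\langle x\rangle^{-\mu}\quad\text{for all }\alpha .\tag{0.2}$$

**Theorem 1.** *Let $N=6$ and $\mu<5/2$. There are potentials satisfying (0.2), and an infinite-dimensional closed subspace $\mathcal H_\infty$, invariant under $e^{-itH}$ and translations, with the following properties.*

*(a) $\mathcal H_\infty$ is orthogonal to all bound states and all clustering states.*

*(b) On $\mathcal H_\infty$, the joint spectral measure of energy and total momentum is absolutely continuous in $\mathbb R^4$.*

*(c) For $0\ne\psi\in\mathcal H_\infty$, the distribution of $x_1/t$ in the state $e^{-itH}\psi$ has no limit as $t\to+\infty$.*

So completeness fails within the absolutely continuous spectrum, and the asymptotic velocity does not exist. The earlier counterexamples known to us use wildly singular potentials [Pe] or long range potentials [Ya].

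The proof rests on a two-body result. In the coordinates $x_1$ and $y=x_2-x_1$, a pair with total momentum $P$ has the Hamiltonian
$$h_V(P)=|D_y|+|D_y-P|+V(y),\qquad D=-i\nabla .$$

**Theorem 2.** *There are $P_*\neq0$, $E_*<0$ and an open ball of velocities with the following property. Let $\omega$ be any smooth real function with $\omega(P_*)=E_*$ and with $\nabla\omega(P_*)$ in this ball. Then there is a real Schwartz potential $V$ such that $\omega(P)$ is a simple isolated eigenvalue of $h_V(P)$ for all $P$ near $P_*$.*

When $\omega$ is affine, the pair has wave packets which travel forever without spreading. Another choice of $\omega$ gives the following, in contrast with the non-relativistic theory [PSS].

**Corollary 3.** *For $N=4$ there are Schwartz pair potentials such that, for an open set of total momenta, the fibers of (0.1) have singular continuous spectrum.*

Our particles are distinguishable and our potentials are not radial. We do not claim that $5/2$ or $N=6$ is optimal. The case of positive masses remains open: there, simple isolated eigenvalues are analytic in $P$, and Theorem 2 is false.

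We now describe the method. Eigenfunctions of massless operators decay only like a power [CMS]. In a pair, either particle can have momentum near zero, so there are two tails:
$$\phi_P(y)\approx \text{const}\cdot|y|^{-4}\big(A^0+A^1e^{iP\cdot y}\big).$$
Because they interfere, the shift $\int U|\phi_P|^2$ caused by a potential $U$ contains the Fourier transform of $|y|^{-8}U$ at $P$. This controls the eigenvalue once its Taylor polynomial of degree five is correct. We adjust that polynomial by adding distant, almost resonant wells.

For Theorem 1 we form three pairs. Two of them, the *walls*, separate at constant velocity. The third, the *messenger*, has several affine pieces in its dispersion relation, and one of these moves exactly with the wall it approaches. In the frame of this wall, a weak oscillating potential couples the envelope $f_0$ of that piece to the envelopes $f_i$ of the moving pieces. Schematically,
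$$i(\partial_t+c_i\cdot\nabla)f_i=B_if_0,\qquad i\partial_tf_0=\sum_iB_if_i .$$
For a long pulse the second equation becomes the constraint $\sum B_if_i=0$, which does not depend on the size of the potential. By varying the ratios of the $B_i$ we can therefore turn the pulse around. This is the dark state mechanism of quantum optics [BTS, FL].

Each reflection from a receding wall lengthens the pulse, so the next reflection needs a weaker potential. We place these potentials on successive dyadic scales and show that the errors are summable. As in [Ya], the new states are then obtained from approximate solutions.

Section 1 proves the estimate for one collision, using Sections 2 and 4. Section 3 deduces Theorem 1. Section 4 constructs the dispersion relations and uses only Lemmas 2.1 and 2.2.

## Section 1. Propagation through a Collision

We need the following form of Theorem 2, which is proved in Section 4. Note that $\|h_V(P)-h_V(P')\|\le|P-P'|$.

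**Proposition 1.1.** *There are $P_*\ne0$ and $v_*$, both in $\mathbb Re_1$, and numbers $E_*<0$ and $\gamma,\varkappa,r_*>0$, such that the following holds.*

*Let $0<r\le r_*$. Let $P_j$ be finitely many distinct points within distance $r$ of $P_*$, all on one sphere centered at $0$. Let $\mathcal Q$ be a finite set within distance $3r$ of $P_*$, disjoint from that sphere. There is $E_0$ with $|E_0-E_*|\le r$, equal to $E_*$ if the sphere contains $P_*$, with this property. For any smooth real functions $\omega_j$ with*
$$\omega_j(P_j)=E_0,\qquad|\nabla\omega_j(P_j)-v_*|<\varkappa,$$
*there is a real Schwartz $V$ such that:*

*(i) $\omega_j(P)$ is a simple negative eigenvalue of $h_V(P)$ for $P$ near $P_j$;*

*(ii) no two of the corresponding eigenfunctions at the points $P_j$ are orthogonal;*

*(iii) $E_0\notin\operatorname{spec}h_V(Q)$ for $Q\in\mathcal Q$, and*
$$\operatorname{spec}h_V(P_*)\subset(E_*-3r,E_*+3r)\cup(E_*+\gamma,\infty).$$

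### The three pairs

Fix $0<\varepsilon<1/10$ with $\mu\le(5-3\varepsilon)/2$, and put
$$\lambda=2^{4-\varepsilon}>8,\qquad\beta=\varkappa/2,\qquad c=\frac{2\beta}{\lambda-1}<\frac{2\beta}7,\qquad v_\pm=v_*\pm\beta e_1 .$$
The messenger is the pair $(1,2)$, and the walls are $(3,4)$ and $(5,6)$. Write
$$x=(X,Y_+,Y_-)=(x_1,x_3,x_5),\qquad y=(x_2-x_1,\,x_4-x_3,\,x_6-x_5),$$
and $Y=(Y_+,Y_-)$. Let $\xi=(k,p_+,p_-)$ be dual to $x$. The Hilbert space is $L^2(dx;\mathcal K)$ with $\mathcal K=L^2(dy)$. Our Hamiltonian will be
$$H=H_0+W_+(X-Y_+)+W_-(X-Y_-),\qquad H_0=h(D_X)+h_+(D_{Y_+})+h_-(D_{Y_-}).\tag{1.1}$$

Apply Proposition 1.1 at the single point $P_*$. This gives operators $h_\pm(p)$ with $h_\pm(P_*)\ge E_*-\gamma/2$ and with the simple eigenvalue
$$E_*+v_\pm\cdot(p-P_*).\tag{1.2}$$
Now fix $r\le\min(r_*,\gamma/100)$ so small that, for $|p-P_*|\le10r$, this eigenvalue exists and is the only spectrum within $20r$ of $E_*$, and no two of its eigenfunctions are orthogonal.

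For the messenger we use twelve points on a circle,
$$P_j=P_*+r\big(0,\cos\tfrac{\pi j}6,\sin\tfrac{\pi j}6\big).$$
The $n$-th collision takes place at the wall $\sigma=(-1)^n$. Let $(e,e',e'')$ be $(e_1,e_2,e_3)$ for even $n$ and $(-e_1,e_3,e_2)$ for odd $n$. Let $z_1,z_2,z_3$ be coordinates in this frame. Suppressing $n$, set
$$(k_0,k_1,k_2,k_3)=(P_{3n+1},P_{3n},P_{3n+2},P_{3n+3}),\qquad(c_0,c_1,c_2,c_3)=(0,\,ce,\,ce',\,-\lambda ce).$$
We choose $h(k)$ to have, near $k_i$, the eigenvalue
$$E_0+(v_\sigma+c_i)\cdot(k-k_i).\tag{1.3}$$
These requirements are consistent for different $n$, since $v_\sigma-\lambda ce=v_{-\sigma}-ce$.

For $\mathcal Q$ we take those points $k_j\pm(k_i-k_0)$, with $1\le i\le3$, $0\le j\le3$ and $n$ arbitrary, which are off the circle. For unit complex numbers, $|\zeta_1+\zeta_2-\zeta_3|=1$ holds exactly when $(\zeta_1-\zeta_3)(\zeta_2-\zeta_3)(\zeta_1+\zeta_2)=0$. The four $k_i$ lie in a quarter circle. So the only combinations on the circle are
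$$k_0+(k_i-k_0)\qquad\text{and}\qquad k_i-(k_i-k_0).\tag{1.4}$$

### The bands

Let $q_\pm=P_*$ for $n=0$. In passing from $n$ to $n+1$, add $k_1-k_3$ to $q_\sigma$. Successive increments of the same wall cancel. Hence $|q_\pm-P_*|\le2r$, and all the data so far have period four in $n$.

Let $\xi_i$ be the point with
$$k=k_i,\qquad p_\sigma=q_\sigma+k_1-k_i,\qquad p_{-\sigma}=q_{-\sigma}.$$
Then $\xi_3$ for $n$ is $\xi_1$ for $n+1$. Let $\Xi$ be the set of points $\xi_j\pm(\xi_i-\xi_0)$, with $i,j$ as above. On the internal variables of the messenger and of the wall $\sigma$, put
$$L(\xi)=h(k)+h_\sigma(p_\sigma)-E_0-E_*-v_\sigma\cdot(k+p_\sigma-2P_*).$$
On $\Xi$ the last term vanishes. There the spectrum of $h(k)-E_0$ lies in $(-7r,7r)\cup(\gamma-4r,\infty)$. The nonzero spectrum of $h_\sigma(p_\sigma)-E_*$ lies above $-\gamma/2-10r$ and outside $(-20r,20r)$. Therefore $0$ is a simple isolated eigenvalue of $L(\xi_i)$, and $L(\xi)$ is invertible at the other points of $\Xi$.

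Take a small $r_1>0$ and a real $\chi\in C_0^\infty(|\xi|<r_1)$ equal to $1$ for $|\xi|\le r_1/2$. Near $\xi_i$, let $\phi(\xi)\in\mathcal K$ be the product of the normalized eigenfunctions for (1.2) and (1.3), chosen as in Lemma 2.2. Define
$$m_i(\xi)=\chi(\xi)\phi(\xi_i+\xi),\qquad J_i=e^{i\xi_i\cdot x}m_i(D),$$
$$\mathcal R(\xi)=\sum_{\xi'\in\Xi}\chi(\xi-\xi')^2L(\xi)^{-1}(1-\Pi(\xi)).$$
Here $\Pi$ is the eigenprojection of the small eigenvalue near each $\xi_i$, and is zero near the other points of $\Xi$. We take $r_1$ so small that all this is defined and the translates of $\chi$ have disjoint supports.

For $p\in\mathbb R^6$, $|p|<r_1/2$, and $i=1,2,3$, the form factors
$$F_i(p)=\langle m_i(0,p),m_0(0,p)\rangle$$
do not vanish, by (ii) and the choice of $r$. They are smooth by Lemma 2.2, because the two momenta of the wall $\sigma$ are different and the other two factors are constant.

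### The pulses and the potentials

The scales of the $n$-th collision are
$$a=2^n,\qquad T=\lambda^n=a^{4-\varepsilon},\qquad\delta=a^{-\varepsilon},\qquad\ell=\delta a,\qquad g=(\delta\ell T)^{-1/2}=a^{-(5-3\varepsilon)/2}.$$
Take a real $\varphi\in C_0^\infty(1,2)$ with $\|\varphi\|_2=1$ and $\varphi(3-s)=\varphi(s)$. Write $\varphi_d(s)=d^{-1/2}\varphi(s/d)$, and set
$$\begin{aligned}u_1(t,z)&=\varphi_{cT}(ct-z_1)\,\varphi_a(z_2)\,\varphi_{2a}(z_3),\\u_2(t,z)&=\varphi_{cT}(ct-z_2)\,\varphi_a(z_1)\,\varphi_{2a}(z_3),\\u_3(t,z)&=\varphi_{\lambda cT}(\lambda ct+z_1)\,\varphi_{4a}(z_2)\,\varphi_{2a}(z_3).\end{aligned}$$
Then $(\partial_t+c_i\cdot\nabla)u_i=0$. Since $\lambda c=c+2\beta$,
$$u_3^{(n)}(t,X-v_\sigma t)=u_1^{(n+1)}(t,X-v_{-\sigma}t).\tag{1.5}$$

Given $\eta$ with $\hat\eta\in C_0^\infty(p\in\mathbb R^6:|p|<r_1/4)$, define
$$\eta_0=\eta,\qquad\eta_{n+1}=\frac{\overline{F_1}F_3}{|F_1F_3|}(D_Y)\,\eta_n .$$
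By Leibniz' rule, $\|\langle Y\rangle^j\eta_n\|\le C_jn^j$ for $n\ge1$. The functions
$$\Theta_n(t)=e^{-it\mathcal E}J_1\big[u_1(t,X-v_\sigma t)\,\eta_n(Y_+-v_+t,Y_--v_-t)\big],\qquad\mathcal E=E_0+2E_*,$$
solve $i\partial_t\Theta_n=H_0\Theta_n$ exactly.

The pulse will be turned in two slabs, with normal coordinates
$$s=(z_1+z_2-3a)/\ell,\qquad\tilde s=(z_2-4z_1)/\ell .$$
Let $\kappa,\tilde\kappa$ be fixed smooth functions of $z/a$, associated respectively with the boxes
$$a\big([1,2]\times[1,2]\times[2,4]\big),\qquad a\big([1,2]\times[4,8]\times[2,4]\big).$$
Each equals $1$ within $a/4$ of its box and is supported within $a/2$ of it. Choose nonnegative $b_{\rm in},b_{\rm out}\in C_0^\infty(-2,2)$ with
$$b_{\rm in}=0\text{ for }s\le-\tfrac12,\qquad b_{\rm out}=0\text{ for }s\ge\tfrac12,\qquad b_{\rm in}+b_{\rm out}>0\text{ on }[-1,1].$$
Put
$$B_1=g\kappa b_{\rm in}(s),\qquad B_2=g\kappa b_{\rm out}(s)+g\tilde\kappa b_{\rm in}(\tilde s),\qquad B_3=2\sqrt\lambda\,g\tilde\kappa b_{\rm out}(\tilde s),$$
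$$w_n(z)=2\sum_{i=1}^3B_i(z)\cos\big((k_i-k_0)\cdot z\big),\qquad W_\pm=\sum_{(-1)^n=\pm1}w_n .\tag{1.6}$$
The support of $w_n$ lies in $\{|z|\le11a,\ 3a/2\le z_3\le9a/2\}$. The layers belonging to one wall are disjoint, and $W_\pm$ satisfy (0.2). They are also $O(\langle z\rangle^{-2})$ and square integrable.

**Theorem 1.2.** *Let $t_n=\lambda^n/2$. For all large $n$,*
$$\big\|e^{-i(t_{n+1}-t_n)H}\Theta_n(t_n)-\Theta_{n+1}(t_{n+1})\big\|\le C_\eta\,2^{-\varepsilon n/2}.\tag{1.7}$$

The passage through one slab is described by an explicit solution.

**Lemma 1.3.** *For $F,\tilde F\in\mathbb C\setminus0$ there are functions $A_{\rm in},A_{\rm out},A_0$, smooth in $(s,F,\tilde F)$, with*
$$i\partial_sA_{\rm in}=b_{\rm in}FA_0,\qquad i\partial_sA_{\rm out}=b_{\rm out}\tilde FA_0,\qquad b_{\rm in}\overline FA_{\rm in}+b_{\rm out}\overline{\tilde F}A_{\rm out}=0 .$$
*They equal $(1,0,0)$ for $s\le-1/2$ and $(0,\theta,0)$ for $s\ge1/2$, where $\theta=-\overline F\tilde F/|F\tilde F|$.*

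*Proof.* On $[-1,1]$ write $(b_{\rm out}|\tilde F|,\,b_{\rm in}|F|)=\nu(\cos\vartheta,\sin\vartheta)$, with $\nu>0$ and $0\le\vartheta\le\pi/2$. Take
$$A_{\rm in}=\cos\vartheta,\qquad A_{\rm out}=\theta\sin\vartheta,\qquad A_0=-\frac{i\overline F}{\nu|F|}\,\partial_s\vartheta ,$$
and extend by constants. $\blacksquare$

*Proof of Theorem 1.2.* Let $\mathbf v=(v_\sigma,v_+,v_-)$ and $\xi_*=(P_*,P_*,P_*)$. We pass to a moving frame by applying $e^{it(\mathcal E+\mathbf v\cdot(D-\xi_*))}$. The generator becomes $L+w+W'$, where
$$L=H_0-\mathcal E-\mathbf v\cdot(D-\xi_*),\qquad w=w_n(X-Y_\sigma),$$
$$W'=(W_\sigma-w_n)(X-Y_\sigma)+W_{-\sigma}(X-Y_{-\sigma}+2\beta te).$$
We have $LJ_i=J_i\,c_i\cdot D_X$. By (1.5), $\Theta_n$ and $\Theta_{n+1}$ become $J_1u_1\eta_n$ and $J_3u_3\eta_{n+1}$, with $z=X$.

Let $A_\bullet$ and $\theta$ be given by Lemma 1.3 at $(s,F_1,F_2)$, and $\tilde A_\bullet$ at $(\tilde s,F_2,F_3)$, where now $F_i=F_i(D_Y)$. Define
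$$f_1=A_{\rm in}u_1\eta_n,\qquad f_2=A_{\rm out}\tilde A_{\rm in}u_2\eta_n,\qquad f_3=\theta\tilde A_{\rm out}u_3\eta_n,$$
$$f_0=\frac c{g\ell}(A_0+\theta\tilde A_0)u_2\eta_n,\qquad\Psi_0=\sum_{i=0}^3J_if_i .$$
At $t=t_n=T/2$ only $f_1$ is nonzero, and it equals $u_1\eta_n$. At $t=t_{n+1}>4T$ only $f_3$ is nonzero, and it equals $u_3\eta_{n+1}$.

With $m_i=m_i(D)$ and $B_i=B_i(X-Y_\sigma)$, introduce the residuals
$$\mathsf r_0=i\partial_tf_0-\sum_{i=1}^3m_0^*B_im_if_i,\qquad\mathsf r_i=i(\partial_t+c_i\cdot\nabla_X)f_i-m_i^*B_im_0f_0\quad(i\ge1).$$
The $B_i$, and the $f_i$ as functions of $X$, are smooth on the scale $\ell$. So, up to $O(a^{-\infty})$, the Fourier transform of $w\Psi_0$ is supported within $r_1/2$ of $\Xi$. Also $w$ leaves the wall $-\sigma$ in its band (1.2), where $L$ acts as $L(D)$. Therefore
$$w\Psi_0=\Big(\sum_iJ_iJ_i^*+L\mathcal R(D)\Big)w\Psi_0+O(a^{-\infty}).$$
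By (1.4), this gives
$$(i\partial_t-L-w)\Psi_0=\sum_{i=0}^3J_i\mathsf r_i-L\mathcal R(D)w\Psi_0+O(a^{-\infty}).\tag{1.8}$$

Let
$$S=(\operatorname{supp}\kappa\cap\{|s|\le2\})\cup(\operatorname{supp}\tilde\kappa\cap\{|\tilde s|\le2\}),\qquad\Sigma_j=\{\operatorname{dist}(X,S)\le j\ell,\ |Y|\le j\ell\}.$$
For $i\ge1$ solve
$$i(\partial_t+c_i\cdot\nabla_X)f_i'=-1_{\Sigma_3}\mathsf r_i,\qquad f_i'(t_n)=0,$$
and put
$$\Psi_1=\sum_{i=1}^3J_if_i',\qquad\Psi_2=-\mathcal R(D)w\Psi_0,\qquad\Psi=\Psi_0+\Psi_1+\Psi_2 .$$
All these vectors have bounded support in $\xi$ and lie in the domain of $H_0$. By (1.8),
$$\begin{aligned}(i\partial_t-L-w-W')\Psi={}&J_0\mathsf r_0+\sum_{i=1}^3J_i(1-1_{\Sigma_3})\mathsf r_i-w\Psi_1\\&+(i\partial_t-w)\Psi_2-W'\Psi+O(a^{-\infty}).\end{aligned}\tag{1.9}$$

Call a term *small* if its norm has integral $O(\delta^{1/2})$ over $[t_n,t_{n+1}]$. Propositions A–D below show that every term on the right of (1.9) is small, and that $\|\Psi_1\|+\|\Psi_2\|\le C\delta$. Duhamel's formula then gives (1.7). $\blacksquare$

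It remains to prove the four propositions. Put $\varrho=(\ell/T)^{1/2}=a^{-3/2}$. Then
$$g\delta\varrho=\delta^{1/2}/T,\qquad\ell^{-2}\le\delta\varrho,\qquad g^2=1/(\delta\ell T),\qquad a^{-4}=\delta/T .$$
So terms of size $g\delta\varrho$, $g\ell^{-2}$, $g^2$, $a^{-4}$, $g/T$ or $T^{-2}$ are small. The part of each $f_i$ in $|Y|>\ell$ is $O(a^{-\infty})$.

**Proposition A (The residuals).** *We have $\|f_i\|+T\|\partial_tf_i\|\le C$, and $\mathsf r_0$ is small. For $i\ge1$, $\mathsf r_i$ vanishes unless $T\le t\le2T$, it satisfies $\|\mathsf r_i\|\le C\delta\varrho/\ell$, and $(1-1_{\Sigma_3})\mathsf r_i$ is small.*

*Proof.* The set $S$ has volume $O(\ell a^2)$, and $|u_i|+T|\partial_tu_i|\le CT^{-1/2}a^{-1}$. Hence
$$\|u_i\|_{L^2(S)}\le C\varrho,\qquad\|f_0\|\le C\varrho/(g\ell)=C\delta^{1/2}.$$
The first assertion follows, and $\partial_tf_0$ is small. The time support follows from the support of $\varphi$ and from $a\ll T$.

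First consider the model residuals, in which $m_i^*B_im_0$ and $m_0^*B_im_i$ are replaced by $B_i(X)F_i$ and $B_i(X)\overline{F_i}$. On $\operatorname{supp}\kappa$ we have $u_3=0$ and $\tilde A_{\rm in}u_2=u_2$. On $\operatorname{supp}\tilde\kappa$ we have $u_1=0$ and $A_{\rm out}u_2=\theta u_2$. Moreover,
$$c_1\cdot\nabla s=c_2\cdot\nabla s=c_2\cdot\nabla\tilde s=c/\ell,\qquad c_3\cdot\nabla\tilde s=4\lambda c/\ell .$$
By Lemma 1.3, the model residuals, apart from $i\partial_tf_0$, would vanish if $u_1=u_2$ on the first part of $S$ and $2\sqrt\lambda u_3=u_2$ on the second. By the definitions and the symmetry of $\varphi$, these identities hold up to $C(\ell/a+a/T)T^{-1/2}a^{-1}$. So the model residuals are $O(\delta\varrho/\ell)$ for $i\ge1$ and $O(g\delta\varrho)$ for $i=0$.

Next we estimate the replacement. Since $\int|\zeta||\hat B_i(\zeta)|d\zeta\le Cg/\ell$ and the $m_j$ are Lipschitz, $\|[m_j^*,B_i]\|\le Cg/\ell$. Commute $B_i$ to the left, replace $D_X$ by $0$ in the multiplier, and replace $X-Y_\sigma$ by $X$. On a vector $f$, the total error is at most
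$$Cg\big(\ell^{-1}\|\langle Y\rangle f\|+\|D_Xf\|\big).\tag{1.10}$$
For $f_0$ this is $O(n\varrho/\ell^2)$, hence $O(\delta\varrho/\ell)$.

For $i\ge1$, first multiply $f_i$ by a smooth cutoff to $|X|\le30a$ which equals $1$ on $|X|\le20a$. By Lemma 2.3 this changes $\mathsf r_0$ by $O(ga^{-2})$. The resulting vector has norm $O(\delta^{-1/2}\varrho)$, and (1.10) is $O(gn\ell^{-1}\delta^{-1/2}\varrho)$. This is $O(g\delta\varrho)$.

Finally, $f_0$ and $(\partial_t+c_i\cdot\nabla)f_i$ are supported in $X\in S$. Two applications of Lemma 2.3, with $d=\ell$, bound $\mathsf r_i$ outside $\Sigma_3$ by $Cg\ell^{-2}$. $\blacksquare$

**Proposition B (The transport correction).** *We have $\|f_i'\|\le C\delta$, and $w\Psi_1$ is small.*

*Proof.* Both slabs are transversal to $c_1,c_2,c_3$. So each characteristic spends time $O(\ell)$ in $\Sigma_6$, and along it $|f_i'|^2\le C\ell\int|\mathsf r_i|^2dt$. Integrating over the characteristics gives
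$$\|f_i'(t)\|^2\le C\ell\int\|\mathsf r_i\|^2dt\le C\delta^2,\qquad\int\|1_{\Sigma_6}f_i'\|^2dt\le C\ell^2\int\|\mathsf r_i\|^2dt\le CT\delta^2\varrho^2 .$$
The rest of $f_i'$ lies at distance at least $\ell$ from the support of $w$. By Lemma 2.3 and the Schwarz inequality,
$$\int\|w\Psi_1\|dt\le CgT(\delta\varrho+\ell^{-2}).\qquad\blacksquare$$

**Proposition C (The nonresonant correction).** *We have $\|\Psi_2\|\le Cg$, and $(i\partial_t-w)\Psi_2$ is small.*

*Proof.* The operator $\mathcal R(D)$ is bounded and $\|w\|\le Cg$. By Proposition A, $\|\Psi_2\|\le Cg$, $\|\partial_t\Psi_2\|\le Cg/T$ and $\|w\Psi_2\|\le Cg^2$. $\blacksquare$

**Proposition D (The other potentials).** *$W'\Psi$ is small.*

*Proof.* No $c_i$ has a component along $e''$. So, up to $O(a^{-\infty})$, all the $f_i$ and $f_i'$ are supported where $1.4a\le(X-Y_\sigma)\cdot e''\le4.6a$. This layer is at distance at least $a/4$ from the support of $W_\sigma-w_n$. By Lemma 2.4, this potential contributes $O(a^{-4})$ on $\Psi_0+\Psi_1$. Since $\|\langle y\rangle w\Psi_0\|\le Cg$, Lemma 2.3 shows that it contributes $O(ga^{-2})$ on $\Psi_2$.

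For the other wall, we claim that $z_1+2\beta t\ge T/C$ on the supports of all the $f_i$ and $f_i'$. For $i=0,1,2$ we have $z_1\ge-3cT/2$ and $2\beta t\ge\beta T$. For $i=3$ we have $z_1\ge-\lambda c(t-T)-O(a)$, so
$$z_1+2\beta t\ge\lambda cT-ct-O(a)\ge\lambda cT/2-O(a).$$
Lemma 2.3, with $d$ a small multiple of $T$, and the bound $|W_{-\sigma}|\le C\langle z\rangle^{-2}$ now give a contribution $O(T^{-2})$ on $\Psi_0+\Psi_1$.

The same lemma localizes $w\Psi_0$, and then $\Psi_2$, to $|x|\le\beta T/10$, up to $O(T^{-2})$. So $\Psi_2$ also contributes $O(T^{-2})$. $\blacksquare$

## Section 2. Auxiliary Estimates

In the first two lemmas, $(P,E)$ ranges over a small neighborhood of a point with $P\ne0$ and $E<0$. Put
$$G=(|D|+|D-P|-E)^{-1},\qquad\mathsf k(y)=|y|^{-2}\langle y\rangle^{-2},\qquad C_{P,E}=\pi^{-2}(|P|-E)^{-2}.$$
Note that $\mathsf k*\langle\cdot\rangle^{-4}\le C\langle\cdot\rangle^{-4}$. The negative spectrum of $h_V(P)$ is discrete.

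**Lemma 2.1.** *The convolution kernel of $G$ is $G^0(y)+e^{iP\cdot y}G^1(y)$, where*
$$|G^\iota(y)|\le C\mathsf k(y),\qquad G^\iota(y)=C_{P,E}|y|^{-4}+O(|y|^{-5})\quad(\iota=0,1).$$
*These relations may be differentiated any number of times in $(P,E)$.*

*Proof.* Cut out a small neighborhood of $k=P$ from the symbol, and translate it to the origin. This gives $\hat G^1$; the rest is $\hat G^0$.

Away from $k=0$ both are smooth symbols of order $-1$. The corresponding kernels are $O(|y|^{-2})$ and decay rapidly. Near $k=0$ both have the form
$$\frac1{b+|k|}=\frac b{b^2-|k|^2}-\frac{|k|}{b^2-|k|^2},\qquad b=|k\mp P|-E,$$
where $b$ is smooth. The kernel of $|D|$ is $-\pi^{-2}|y|^{-4}$ for $y\ne0$, and the assertions follow. $\blacksquare$

Let $V$ be real and Schwartz. Suppose that $h_V$ has a simple eigenvalue at the given point, with eigenfunction $\phi$. Choose $f\in C_0^\infty$ with $\langle f,\phi\rangle\ne0$, and put $\tilde V=V+|f\rangle\langle f|$.

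At the given point $h_{\tilde V}-E$ is injective, as one sees by pairing with $\phi$. Hence it is invertible nearby. Define
$$\rho=(1+\tilde VG)^{-1}f,\qquad\psi=G\rho=(h_{\tilde V}-E)^{-1}f,\qquad\mathcal F(P,E)=\langle f,\psi\rangle .\tag{2.1}$$
Then $E$ is an eigenvalue of $h_V(P)$ exactly when $\mathcal F=1$, and $\psi$ is then an eigenfunction. Also $\partial_E\mathcal F=\|\psi\|^2>0$.

**Lemma 2.2.** *The function $\mathcal F$ and the eigenvalue $E(P)$ are smooth, also with respect to finitely many linear parameters in $V$. We have $\psi=\psi^0+e^{iP\cdot y}\psi^1$, with $|\psi^\iota|\le C\langle y\rangle^{-4}$ and*
$$\psi^\iota(y)=C_{P,E}A^\iota|y|^{-4}+O(|y|^{-5}),\qquad A^\iota=\int e^{-i\iota P\cdot y}\rho(y)\,dy .\tag{2.2}$$
*These relations may be differentiated in $(P,E)$. They also hold for the normalized eigenfunction $\phi_P=\psi/\|\psi\|$, with $\rho=-V\phi_P$. The overlap $\langle\phi_{P'},\phi_P\rangle$ is smooth for $P'\ne P$.*

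*Proof.* A derivative of order $m$ of the kernel of $G$ is bounded by $C\langle y\rangle^m\mathsf k(y)$. So $\tilde VG$ is $C^m$ as an operator on $\langle y\rangle^{-M}L^2$ when $M>m$. Its range on $L^2$ lies in this space, so $1+\tilde VG$ is invertible there too.

Thus $\rho$ is smooth with values in every weighted $L^2$ space. Use $\rho=f-\tilde VG\rho$ twice, with $\mathsf k\in L^{4/3}$ and Young's inequality. This gives the same conclusion in every weighted $L^\infty$ space. Now (2.2) follows from $\psi^\iota=G^\iota*(e^{-i\iota P\cdot y}\rho)$. The implicit function theorem gives $E(P)$, and $\|\psi\|^2=\partial_E\mathcal F$ is smooth.

Finally, $\hat\phi_P(k)=\hat\rho(k)/(|k|+|k-P|-E(P))$. The integrand of the overlap is singular only at the three distinct points $0,P,P'$. Localize near each of them and translate it to the origin. One can then differentiate under the integral. $\blacksquare$

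We call the numbers $A^0,A^1$ of the normalized eigenfunction its *tail coefficients*.

The next two lemmas concern the operators of Section 1. Let $\mathcal K^1=\langle y\rangle^{-1}\mathcal K$.

**Lemma 2.3.** *Let $m$ be one of the multipliers $m_i:\mathbb C\to\mathcal K$, $m_i^*:\mathcal K\to\mathbb C$, or $\mathcal R:\mathcal K^1\to\mathcal K$. For $d\ge1$, the operator $m(D)$ differs by $O(d^{-2})$ in norm from an operator which enlarges supports in $x$ by at most $d$.*

*Proof.* It suffices to show
$$\|m(\xi+\zeta)+m(\xi-\zeta)-2m(\xi)\|\le C|\zeta|^2 .\tag{2.3}$$
Indeed, convolve $m$ with an even Schwartz approximate identity of width $1/d$, whose Fourier transform is supported in $|x|\le d$. By (2.3), this changes $m$ by $O(d^{-2})$.

Since $|y|^2\langle y\rangle^{-4}\in L^2(\mathbb R^3)$, Lemma 2.2 shows that $m_i$ is $C^2$. It is also bounded in $\mathcal K^1$.

The multiplier $\mathcal R$ is built from smooth cutoffs and contour integrals of $R(\xi)=(L(\xi)-\tau)^{-1}$. By the resolvent identity, the second difference of $R$ is
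$$-R(\xi)\big[L(\xi+\zeta)+L(\xi-\zeta)-2L(\xi)\big]R(\xi)+O(|\zeta|^2).$$
In $\mathbb R^3$ we have $0\le|k+\zeta|+|k-\zeta|-2|k|\le|\zeta|^2/|k|$. Hardy's inequality in momentum space gives $\||D_y-P|^{-1}f\|\le2\||y|f\|$. So the bracket is $O(|\zeta|^2)$ from $\mathcal K^1$ to $\mathcal K$. Since $[L(\xi),y]$ is bounded, $R(\xi)$ is bounded on $\mathcal K^1$. This proves (2.3). $\blacksquare$

**Lemma 2.4.** *Suppose that $\operatorname{dist}(X-Y_\sigma,\operatorname{supp}W)\ge d\ge1$ on the support of $f$. Then*
$$\|W(X-Y_\sigma)J_if\|\le Cd^{-4}\|W\|_{L^2(\mathbb R^3)}\|f\| .$$

*Proof.* Let $\nu$ label the three pairs. By Lemma 2.2 and integration by parts in $\xi$, the kernel of $m_i(D)$ is bounded by
$$C\prod_\nu\langle y^\nu\rangle^{-4}\big(\langle x^\nu\rangle^{-8}+\langle x^\nu+y^\nu\rangle^{-8}\big).$$
Apply the Schwarz inequality in the convolution, and integrate over $y$. Since $\langle\cdot\rangle^{-8}*\langle\cdot\rangle^{-8}\le C\langle\cdot\rangle^{-8}$, we obtain
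$$\|J_if(x)\|_{\mathcal K}^2\le C\Big(\prod_\nu\langle x^\nu\rangle^{-8}\Big)*|f|^2 .$$
Hence $\|WJ_if\|^2\le C\int(|W|^2*\langle\cdot\rangle^{-8})(X-Y_\sigma)\,|f|^2dx$, which gives the claim. $\blacksquare$

## Section 3. Failure of Asymptotic Completeness

*Proof of Theorem 1.* Take the Hamiltonian (1.1), (1.6). The errors in Theorem 1.2 are summable, so
$$\Omega\eta=\lim_{n\to\infty}e^{it_nH}\Theta_n(t_n)\tag{3.1}$$
exists. Since $\|\Theta_n\|\to\|\eta\|$, the map $\Omega$ extends to an isometry on all $\eta$ with $\hat\eta\in L^2(|p|<r_1/4)$. Let $\mathcal H_\infty$ be its range. By density it suffices to consider smooth $\hat\eta$ below.

*Part (b).* For $0\le t\le3T/4$, the envelope of $\Theta_n(t)$ has $|X-Y_\sigma|\ge T/C$, up to $O(a^{-\infty})$. By Lemma 2.3,
$$\|W_\sigma\Theta_n(t)\|\le CT^{-2}.\tag{3.2}$$
For $t-t_n$ bounded, the same holds for $W_{-\sigma}$. Hence, for fixed $\tau$,
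$$e^{-i\tau H}\Theta_n(t_n)=\Theta_n(t_n+\tau)+o(1).$$
A fixed translation in space or time changes $u_1$ by $o(1)$. Translations commute with the map $\eta\mapsto\eta_n$. The three components of $\xi_1$ add up to $P_0+2P_*$ for every $n$. Therefore $\Omega$ intertwines the energy and the total momentum with multiplication of $\hat\eta$ by
$$\big(\mathcal E+v_+\cdot p_++v_-\cdot p_-,\ \ P_0+2P_*+p_++p_-\big).$$
This affine map from $\mathbb R^6$ to $\mathbb R^4$ is onto, because $v_+\ne v_-$. This proves (b) and the invariance of $\mathcal H_\infty$.

*Part (a).* In the state $\Theta_n(t_n)$ the distance between the walls tends to infinity. So $\Omega\eta$ is orthogonal to every bound state. For clustering states it is enough to show that
$$e^{it_nH_{\mathcal D}}\Theta_n(t_n)\rightharpoonup0\quad\text{along a subsequence}.\tag{3.3}$$

Suppose first that $\mathcal D$ splits one of the three pairs, say $(1,2)$. Particle $2$ interacts only with particle $1$, so it is free under $H_{\mathcal D}$. Let $\Phi=\Phi_2(x_2)\otimes\Phi'$ with $\hat\Phi_2\in C_0^\infty(\mathbb R^3\setminus0)$. For each $d$,
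$$\|1(|x_1-x_2|<d)\,e^{-itH_{\mathcal D}}\Phi\|\le Cd^{3/2}\|e^{-it|p|}\Phi_2\|_\infty\|\Phi'\|\to0 .$$
On the other hand, $\||x_1-x_2|\Theta_n\|\le C$. Such $\Phi$ span a dense set, so (3.3) holds. The other two pairs are treated using particles $4$ and $6$.

Suppose next that $\mathcal D$ splits no pair. Then at least one of $W_\pm$ is absent from $H_{\mathcal D}$. Take $n$ of the parity for which $W_{-\sigma}$ is absent. By (3.2) and Duhamel's formula,
$$e^{it_nH_{\mathcal D}}\Theta_n(t_n)=\Theta_n(0)+O(T^{-1}).$$
The state $\Theta_n(0)$ is concentrated in $|X|\ge cT/2$, so it tends weakly to zero.

*Part (c).* On the support of $u_1(t_n,\cdot)$ we have $z_1\ge-3ct_n$. Hence
$$(-1)^n(X/t_n-v_*)\cdot e_1\ge\beta-3c>\beta/7$$
on the envelope of $\Theta_n(t_n)$. By (3.1) and Lemma 2.3, the distribution of $x_1/t_n$ concentrates in the half-space $(-1)^n(v-v_*)\cdot e_1\ge\beta/8$. These two closed half-spaces are disjoint, so there is no limit. $\blacksquare$

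## Section 4. Prescribed Dispersion Relations

We now prove Proposition 1.1. Apart from that statement, the notation of Section 1 is no longer in use.

Choose a radial $V_*\le0$ in $C_0^\infty$ such that $h_{V_*}(0)=2|D|+V_*$ has negative spectrum. Its ground state is simple and positive, because the Poisson kernel is positive. So for small $P$ the lowest eigenvalue $\mathsf E(P)$ of $h_{V_*}(P)$ is simple and negative, and its tail coefficients do not vanish.

The function $\mathsf E$ is radial. It is strictly increasing in $|P|$ by the variational principle, since $|k+tP/2|+|k-tP/2|$ is strictly increasing in $t\ge0$ for almost every $k$.

Fix a small $P_*\in\mathbb Re_1\setminus0$, and put
$$E_*=\mathsf E(P_*),\qquad v_*=\nabla\mathsf E(P_*),\qquad E_0=\mathsf E(P_j).$$
Choose $\gamma>0$ such that $E_*+\gamma<0$ and the rest of the spectrum of $h_{V_*}(P_*)$ lies strictly above $E_*+\gamma$.

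Call a real $V\in C_0^\infty$ *admissible* if $E_0$ is a simple eigenvalue of every $h_V(P_j)$, with nonzero tail coefficients, and (ii) and (iii) of Proposition 1.1 hold. For small $r_*$, the potential $V_*$ is admissible.

**Lemma 4.1.** *Let $h_V$ have simple negative eigenvalues, with nonzero tail coefficients, at finitely many distinct points $P_j$ near $P_*$. For every $m$, the map from real perturbations in $C_0^\infty$ to the Taylor polynomials of degree $m$ of these eigenvalues has a surjective derivative.*

*Proof.* The first variation of an eigenvalue is $\int\delta V\,|\phi_P|^2$. If the claim fails, there are real polynomials $q_j$, not all zero, such that
$$\sum_jq_j(\partial_P)|\phi_P(y)|^2\big|_{P=P_j}=0\quad\text{for all }y .$$
Let $d$ be their largest degree, and let $q_j^d$ be their homogeneous parts of degree $d$. By (2.2), the left side is
$$|y|^{-8}\Big(\alpha+2\operatorname{Re}\sum_j\beta_j\,q_j^d(iy)\,e^{iP_j\cdot y}\Big)+O(|y|^{d-9}).$$
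Here $\beta_j\ne0$, and the constant $\alpha$ is present only if $d=0$. Along a generic ray the frequencies $\pm P_j\cdot y/|y|$ are distinct and nonzero. A trigonometric polynomial which tends to zero vanishes identically. So all $q_j^d$ vanish, a contradiction. $\blacksquare$

Apply this lemma to $V_*$ at $P_*$ with $m=1$, and use the inverse function theorem. For small $\varkappa$, and then small $r_*$, we obtain the following.

For each $j$ and each $v$ with $|v-v_*|<20\varkappa$, there is an *auxiliary well* in $C_0^\infty$, close to $V_*$, whose lowest eigenvalue has value $E_0$ and gradient $v$ at $P_j$. Its lowest eigenvalue at $P_*$ is within $2r$ of $E_*$. By a further small perturbation, using Lemma 4.1 at several points, we keep this value and gradient and remove $E_0$ from its spectrum at $\mathcal Q$ and at the other $P_i$. In particular it satisfies (iii).

We may also assume that $|\nabla\mathsf E(P_j)-v_*|<\varkappa$. Finally, we may assume that the tail coefficients at $P_j$, both of $V_*$ and of the auxiliary wells, are *standard*. By this we mean that their moduli differ by less than ten percent from those of $V_*$ at $P_*$.

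The next step uses a Birman–Schwinger reduction for distant wells, in the spirit of [KS].

**Lemma 4.2.** *Let $V$ be admissible, with eigenvalue $E(P)$ near $P_j$. Let $1\le m\le5$, $|v-v_*|<20\varkappa$ and $w=\nabla E(P_j)-v$. Let $b=1/10$ if $m=1$, let $b>0$ if $m=3,5$, and let $b\ne0$ be real if $m=2,4$. If $m=1$, assume that the tail coefficients at $P_j$ are standard.*

*Then there is an admissible potential whose eigenvalues have the same Taylor polynomials of degree $m$ at all the $P_i$, except that*
$$b\,\big(-w\cdot(P-P_j)\big)^m\tag{4.1}$$
*is added at $P_j$. The tail coefficients at the other $P_i$ change as little as we wish.*

*Proof.* By Lemma 4.1 there is a finite-dimensional family $V_z$, with $V_0=V$, whose collection of Taylor polynomials is that of $V$ plus $z$. Here $z$ ranges over a small closed ball, and all limits below are uniform in $z$.

Let $V_1=V_z$. Let $V_2$ be $(1+\varsigma)$ times the auxiliary well with gradient $v$, where $\varsigma$ is small. We consider
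$$V_1+V_2(\cdot-d),\qquad R=|d|\to\infty .$$

*The eigenvalue equation.* For $\nu=1,2$, define $f_\nu,\tilde V_\nu,\rho_\nu,\mathcal F_\nu$ as in (2.1). Translate the second well and $f_2$ by $d$. Let $\tilde h$ be the operator containing both $\tilde V_\nu$, and put
$$M_{\nu\nu'}=\langle f_\nu,(\tilde h-E)^{-1}f_{\nu'}\rangle .$$
To invert $\tilde h-E$, write $1+(\tilde V_1+\tilde V_2)G$ as a block matrix on the supports of the two wells. Its diagonal blocks are invertible. By Lemma 2.1 its off-diagonal blocks are $O(R^{-4})$, and each derivative in $(P,E)$ costs at most a factor $R$. The Neumann series gives
$$M_{\nu\nu}=\mathcal F_\nu+O(R^{-8}),\qquad M_{12}=C_{P,E}R^{-4}\big(\overline{A_1^0}A_2^0+e^{-iP\cdot d}\,\overline{A_1^1}A_2^1\big)+O(R^{-5}),$$
with the same rule for derivatives. We let $d\to\infty$ with $e^{-iP_j\cdot d}$ fixed, and chosen so that the bracket is nonzero at $P_j$.

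The eigenspace at energy $E$ is isomorphic to $\ker(M-1)$. Since $M_{\nu\nu}\to\mathcal F_\nu$ in $C^7$, we can write
$$M_{\nu\nu}-1=n_\nu(P,E)\,\big(E-E_\nu^R(P)\big).$$
Here $n_\nu>0$ and $E_\nu^R$ converge in $C^6$, the latter to the eigenvalue of the single well. The eigenvalue equation is
$$(E-E_1^R)(E-E_2^R)=\tau_R,\qquad\tau_R=|M_{12}|^2/(n_1n_2).\tag{4.2}$$

*Tuning the resonance.* The eigenvalue of the second well has nonzero derivative in $\varsigma$, because its potential energy is negative. So there is $\varsigma(z)$, depending only on the constant term of $z$ at $P_j$, for which the two single wells have the same eigenvalue at $P_j$. Let $\tau=\tau(z)>0$ be the limit of $R^8\tau_R$ at this crossing.

Define $s$ by $s\tau=|b|$ for $m\ge2$ and $s\tau=9/64$ for $m=1$. By the implicit function theorem, choose $\varsigma=\varsigma(z)+o(1)$, continuously in $z$, such that
$$E_1^R(P_j)-E_2^R(P_j)=\Delta:=(\operatorname{sgn}b)\,(sR^8)^{-1/(m+1)} .$$
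Because $m\le5$, we have $R\Delta\to0$. Substitute
$$P=P_j+\Delta\zeta,\qquad E=E_1^R(P)+R^{-8}\Delta^{-1}u .$$
Then (4.2) becomes
$$u\,\big(1+w(z)\cdot\zeta+R^{-8}\Delta^{-2}u\big)=\tau+o(1).\tag{4.3}$$
The error tends to zero in $C^6$ on bounded sets of $(\zeta,u)$. The vector $w(z)$ is the difference of the gradients of the two single wells, and $w(0)=w$.

If $m\ge2$, then $R^{-8}\Delta^{-2}\to0$, and (4.3) has a solution converging in $C^6$ near $\zeta=0$ to $\tau/(1+w(z)\cdot\zeta)$. The Taylor term of degree $l$ of $E-E_1^R$ carries the factor $R^{-8}\Delta^{-1-l}$. So it tends to zero for $l<m$, and to (4.1), with $w(z)$ in place of $w$, for $l=m$.

If $m=1$, then $R^{-8}\Delta^{-2}=s$. Take the positive root. In the limit $su(0)=1/8$ and $s\nabla u(0)=-w(z)/10$. So the same conclusion holds.

At the other points $P_i$ the second well has no spectrum near $E_0$. There we omit $f_2$, and the same block argument shows that the eigenvalue converges in $C^6$ to that of $V_z$.

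*Making the correction exact.* The Taylor polynomials of the new potential depend continuously on $z$. They converge uniformly to those of $V$, plus $z$, plus (4.1) with $w(z)$. Now $w(z)$ depends only on the terms of $z$ of degree at most one. So the derivative of this limit map is triangular, with diagonal entries $1$ or $9/10$. By Brouwer's theorem, for large $R$ the desired polynomials are attained exactly at some $z_R$, with $z_R\to0$.

*Admissibility.* The eigenvalue at $P_j$ is simple, since $M_{12}\ne0$. Its eigenfunction is $\sum_\nu\alpha_\nu(\tilde h-E)^{-1}f_\nu$, where $\alpha\in\ker(M-1)$. The ratio of the weights of the two wells is
$$\frac{n_2|\alpha_2|^2}{n_1|\alpha_1|^2}=\frac{E-E_1^R}{E-E_2^R}.$$
This tends to $0$ for $m\ge2$ and to $1/9$ for $m=1$. In the second case the normalized amplitudes tend to $\sqrt{9/10}$ and $\sqrt{1/10}$, and two standard tail coefficients cannot cancel with these weights. So the tail coefficients stay nonzero.

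The part in the distant well tends weakly to zero. At the other $P_i$, the eigenfunctions and their tail coefficients converge to the old ones. Hence (ii) persists.

Finally, by the block argument, a compact set of negative energies which avoids the spectra of both wells avoids the spectrum of their sum for large $R$. The operators are uniformly bounded below, so (iii) persists. $\blacksquare$

We apply the lemma finitely many times, starting from $V_*$. First take $m=1$ at each $P_j$, with $v=10\nabla\omega_j(P_j)-9\nabla\mathsf E(P_j)$. This produces the prescribed gradients.

Then take $m=2,3,4,5$ in turn. Every homogeneous polynomial of degree $m$ is a finite real combination of powers of linear forms. All small $w$ are available, and for odd $m$ a sign can be absorbed in $w$. We obtain an admissible $V$ whose eigenvalues satisfy
$$E(P)-\omega_j(P)=O(|P-P_j|^6).\tag{4.4}$$

**Lemma 4.3.** *For this $V$ and all large $R$, there is a real Schwartz $U$, with $\|U\|_\infty\le C/R$, such that $\omega_j(P)$ is an eigenvalue of $h_{V+U}(P)$ whenever $|P-P_j|\le1/R$.*

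*Proof.* Near $P_j$ use (2.1) with $E=\omega_j(P)$ and $P=P_j+\zeta/R$. Write $\tilde G=(h_{\tilde V}-E)^{-1}$. We must solve, for $|\zeta|\le1$,
$$\mathcal F_j^U:=\mathcal F_j+\sum_{n\ge1}(-1)^n\langle\psi,U(\tilde GU)^{n-1}\psi\rangle=1 .\tag{4.5}$$
By (4.4), the functions $\mathsf e_j(\zeta)=R^6(\mathcal F_j-1)$ are bounded in $C^\infty(|\zeta|\le2)$, uniformly in $R$. By (2.2),
$$|\psi|^2=|y|^{-8}\big(\alpha_j+2\operatorname{Re}(\beta_je^{iP\cdot y})\big)+\sum_{\iota=0,\pm1}e^{i\iota P\cdot y}\,O(|y|^{-9}+R^{-1}|y|^{-8}).\tag{4.6}$$
Here $\alpha_j$ and $\beta_j\ne0$ are constants, and the bounds on the remainders hold for all $\zeta$-derivatives.

For $g(\zeta)=\int e^{i\zeta\cdot z}u(z)dz$, put $\|g\|_M=\int\langle z\rangle^M|u|\,dz$. Our unknown is a family $g=(g_j)$ of real functions supported in $|\zeta|\le2$, normed by the sum over $j$. For such functions, $|\partial^\alpha u_j(z)|\le C_{M,\alpha}\langle z\rangle^{-M}\|g\|_M$. Set
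$$U(y)=R^{-9}|y|^8\chi_0(y)\sum_j\operatorname{Re}\big(\beta_j^{-1}e^{-iP_j\cdot y}u_j(y/R)\big).$$
The fixed smooth cutoff $\chi_0$ equals $1$ for large $y$. It vanishes within distance $1$ of a ball, centered at $0$, which supports all the $\tilde V$. With $C$ independent of $M$,
$$|U(y)|\le\frac{C\|g\|_9}{R\langle y/R\rangle},\qquad\int\langle y/R\rangle^M\langle y\rangle^{-8}|U|\,dy\le CR^{-6}\|g\|_M .\tag{4.7}$$

Define the real functions $N_j(g)$ by
$$R^6(\mathcal F_j^U-1)=\mathsf e_j-g_j+N_j(g).$$
Let $\chi\in C_0^\infty(|\zeta|<2)$ be real and equal to $1$ on the unit ball. We claim that on any fixed ball in $\|\cdot\|_9$, for large $R$ and all $M\ge9$,
$$\|\chi N(g)\|_M\le CR^{-1}\|g\|_M+C_MR^{-1}\|g\|_{M-1},\tag{4.8}$$
$$\|\chi N(g)-\chi N(g')\|_9\le CR^{-1}\|g-g'\|_9 .\tag{4.9}$$
Neither $C$ nor the lower bound on $R$ depends on $M$. We use the elementary bound
$$\|A(\zeta)e^{i\zeta\cdot z}\|_M\le C\|A\|_{C^4}\langle z\rangle^M+C_M\|A\|_{C^{M+4}},\qquad\operatorname{supp}A\subset\{|\zeta|\le2\},\tag{4.10}$$
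which follows from $(s+t)^M\le2s^M+C_Mt^M$.

*The linear term.* If $\chi_0$ is replaced by $1$, the integral of $U$ against the main term of (4.6) is exactly $R^{-6}g_j(\zeta)$. All other contributions to that integral evaluate some $g_i$ at a point of size comparable to $R$, and vanish. Removing $\chi_0$ costs $C_MR^{-9}\|g\|_0$.

By (4.10), the remainder in (4.6) contributes at most
$$R^{-7}\sum_i\int(1+|z|^{-1})\big(C\langle z\rangle^M+C_M\big)|u_i(z)|\,dz .$$
Since $\|u_i\|_\infty\le C\|g\|_0$, these terms satisfy (4.8) after multiplication by $R^6$.

*The terms with $n\ge2$.* We have $\tilde G=G-G(1+\tilde VG)^{-1}\tilde VG$. The middle factor is smooth in $P$ and acts within the fixed ball. Also $\langle y\rangle^{-4}\langle y'\rangle^{-4}\le C\mathsf k(y-y')$. By Lemmas 2.1 and 2.2, the $n$-th term of (4.5) is therefore a sum of at most $C^n$ integrals
$$\int e^{iP\cdot\sum\iota_ly_l}A(P,y_1,\dots,y_n)\prod_lU(y_l)\,dy_l,\qquad\iota_l\in\{0,\pm1\}.$$
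By Leibniz' rule,
$$|\partial_P^\alpha A|\le C_\alpha n^{|\alpha|}C^n\langle y_1\rangle^{-4}\,\mathsf k(y_1-y_2)\cdots\mathsf k(y_{n-1}-y_n)\,\langle y_n\rangle^{-4}.$$
Put $z_l=y_l/R$, and let $z_*$ be the longest of these vectors. Then
$$\Big\langle\sum\iota_lz_l\Big\rangle^M\le2\langle z_*\rangle^M+C_Mn^M\langle z_*\rangle^{M-1}\max_{l\ne*}|z_l| .$$
For $l\ne*$, estimate $U(y_l)$ and $|z_l|U(y_l)$ by the first bound in (4.7). Integrating over these $y_l$ gives $C^n\langle y_*\rangle^{-8}$, one factor $\langle y_*\rangle^{-4}$ from each end of the chain. Now use (4.10) and the second bound in (4.7). The $\|\cdot\|_M$ norm of $\chi R^6$ times the $n$-th term is at most
$$\big(CR^{-1}\|g\|_9\big)^{n-1}\big(C\|g\|_M+C_Mn^{M+4}\|g\|_{M-1}\big).$$
Summation proves (4.8). Each term is multilinear in $g$, so the same estimates prove (4.9).

*The fixed point.* For large $R$, the map $g\mapsto\chi(\mathsf e+N(g))$ is a contraction on a fixed ball in $\|\cdot\|_9$. Its fixed point solves (4.5) for $|\zeta|\le1$. By (4.8), the iterates starting from $0$ satisfy
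$$\|g^{(l+1)}\|_M\le C_M+\tfrac12\|g^{(l)}\|_M+C_M\|g^{(l)}\|_{M-1}.$$
By induction on $M$ they are bounded in every norm. By Fatou's lemma, so is the limit. Hence $U$ is Schwartz. $\blacksquare$

*Proof of Proposition 1.1 and Theorem 2.* Take $V+U$ with $R$ large. Simplicity of the eigenvalues, (ii) and (iii) are stable under perturbations of small norm. This proves the proposition. Theorem 2 is the case of the single point $P_*$. $\blacksquare$

*Proof of Corollary 3.* Let $\mathcal C\subset\mathbb R$ be closed and nowhere dense, with positive measure in every neighborhood of $0$. Let $\mathsf f$ be smooth, with $\mathsf f(0)=0$ and with $\mathsf f'\ge0$ vanishing exactly on $\mathcal C$. Then $\mathsf f$ is strictly increasing and $\mathsf f(\mathcal C)$ has measure zero.

Take two pairs which do not interact with each other, with the dispersion relations
$$E_*+v_*\cdot(k-P_*)+\mathsf f\big((k-P_*)\cdot e_1\big)\qquad\text{and}\qquad E_*+v_*\cdot(p-P_*)$$
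near $P_*$. Fix a total momentum $k+p$ near $2P_*$. The fiber Hamiltonian has a reducing subspace on which it is multiplication by a constant plus $\mathsf f((k-P_*)\cdot e_1)$, for $k$ in a ball about $P_*$.

There are nonzero functions supported where $(k-P_*)\cdot e_1\in\mathcal C$. Their spectral measures have no atoms and are carried by a set of measure zero. $\blacksquare$

## References

[BTS] K. Bergmann, H. Theuer, B. W. Shore, *Coherent population transfer among quantum states of atoms and molecules*, Rev. Mod. Phys. **70** (1998), 1003–1025.

[BrSo] M. Breeling, A. Soffer, *Three-body dispersive scattering*, arXiv:1901.09438.

[CMS] R. Carmona, W. C. Masters, B. Simon, *Relativistic Schrödinger operators: asymptotic behavior of the eigenfunctions*, J. Funct. Anal. **91** (1990), 117–142.

[Da] M. Damak, *On the spectral theory of dispersive N-body Hamiltonians*, mp_arc 97-329.

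[De1] J. Dereziński, *The Mourre estimate for dispersive N-body Schrödinger operators*, Trans. Amer. Math. Soc. **317** (1990), 773–798.

[De2] J. Dereziński, *Asymptotic completeness of long-range N-body quantum systems*, Ann. of Math. **138** (1993), 427–476.

[DyG] W. Dybalski, C. Gérard, *A criterion for asymptotic completeness in local relativistic QFT*, arXiv:1308.5187.

[DyM] W. Dybalski, J. S. Møller, *The translation invariant massive Nelson model: III. Asymptotic completeness below the two-boson threshold*, arXiv:1210.6645.

[FL] M. Fleischhauer, M. D. Lukin, *Dark-state polaritons in electromagnetically induced transparency*, Phys. Rev. Lett. **84** (2000), 5094–5097.

[Ge] C. Gérard, *The Mourre estimate for regular dispersive systems*, Ann. Inst. H. Poincaré Phys. Théor. **54** (1991), 59–88.

[Gr] G. M. Graf, *Asymptotic completeness for N-body short-range quantum systems: a new proof*, Comm. Math. Phys. **132** (1990), 73–101.

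[KS] M. Klaus, B. Simon, *Binding of Schrödinger particles through conspiracy of potential wells*, Ann. Inst. H. Poincaré A **30** (1979), 83–87.

[Pe] D. B. Pearson, *An example in potential scattering illustrating the breakdown of asymptotic completeness*, Comm. Math. Phys. **40** (1975), 125–146.

[PSS] P. Perry, I. M. Sigal, B. Simon, *Spectral analysis of N-body Schrödinger operators*, Ann. of Math. **114** (1981), 519–567.

[Sig-Sof] I. M. Sigal, A. Soffer, *The N-particle scattering problem: asymptotic completeness for short-range systems*, Ann. of Math. **126** (1987), 35–108.

[So] A. Soffer, *Dynamics and scattering of a massless particle*, arXiv:1606.03516.

[Ya] D. Yafaev, *New channels of scattering for three-body quantum systems with long-range potentials*, Duke Math. J. **82** (1996), 553–584.

[Zi] L. Zielinski, *Scattering for a dispersive charge transfer model*, Ann. Inst. H. Poincaré Phys. Théor. **67** (1997), 339–386.
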